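\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmi}{Theorem I}
\newtheorem*{thmii}{Theorem II}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

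\begin{document}

\title[A converse to the theorem of Sodin and Yuditskii]{The isospectral torus of almost periodic operators: a converse to the theorem of Sodin and Yuditskii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which spectra carry an isospectral torus. Let $S\subset\R$ be compact and regular for the Dirichlet problem, with no portion of zero Lebesgue measure. We prove that all reflectionless Jacobi matrices with spectrum $S$ are almost periodic if and only if $S$ is a Widom set on which the Direct Cauchy Theorem holds. The ``if'' part is the theorem of Sodin and Yuditskii. When the gap labels are rationally independent, a single almost periodic reflectionless operator forces the same conclusion, also for Schr\"odinger operators on the line.

We show further that an almost periodic Jacobi matrix whose spectrum is a Cantor set of measure zero has rationally dependent gap labels. It follows that for almost every self-similar Cantor set generated by two maps, the recurrence coefficients of the self-similar measures and of the equilibrium measure are not asymptotically almost periodic. This disproves a conjecture of Mantica.
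\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of the Main Results}\label{sec.1}

Let $a_n>0$ and $b_n\in\R$, $n\in\Z$, be bounded sequences, and let $V$ be a bounded real function on $\R$. Consider the Jacobi matrix and the Schr\"odinger operator
\begin{align*}
[J\psi](n)&=a_{n-1}\psi(n-1)+b_n\psi(n)+a_n\psi(n+1),\\
[H_Vy](x)&=-y''(x)+V(x)y(x).
\end{align*}
Either operator is called reflectionless if, at every site, the diagonal of its Green function has purely imaginary boundary values almost everywhere on the spectrum. For a closed set $S\subset\R$, let $\cR(S)$ be the set of reflectionless operators with spectrum $S$. These are Jacobi matrices if $S$ is compact and Schr\"odinger operators otherwise. The bounded components $G_j=(E_j^-,E_j^+)$ of $\R\setminus S$ are the gaps. We write $T^x$ for the shift by $x$, where $x\in\Z$ or $x\in\R$. Almost periodicity is understood in the sense of Bohr.

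For periodic operators, $\cR(S)$ is a torus on which the shift acts as a translation. The inverse spectral theory of almost periodic operators, and its applications to the KdV and Toda flows, rest on extensions of this fact. Damanik, Goldstein and Lukic \cite{DGL} start from a small analytic quasi-periodic potential with Diophantine frequency, and prove that $\cR(S)$ is a torus of quasi-periodic potentials. Sodin and Yuditskii \cite{SY95,SY97} start from the set $S$ and impose the following conditions.

\begin{defi}\label{def:widom}
Let $\Omega$ be the complement of the closure of $S$ in the Riemann sphere. We call $S$ regular if $\Omega$ is regular for the Dirichlet problem. Set $z_0=\infty$ if $S$ is compact, and fix $z_0<\min S$ otherwise. Let $\cG(z,w)$ be the Green function of $\Omega$ and $\cG(z)=\cG(z,z_0)$. For regular $S$, the function $\cG$ has one critical point $c_j$ in each gap. A regular set is a \emph{Widom set} if
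\[
h:=\sum_jh_j<\infty,\qquad h_j:=\cG(c_j).
\]
Let then $\Delta$ be the multivalued analytic function with $\log|\Delta|=-\sum_j\cG(\cdot,c_j)$. The \emph{Direct Cauchy Theorem} (DCT) holds if
\begin{equation}\label{eq:DCT}
\oint\frac F\Delta\,d\omega=\frac{F(z_0)}{\Delta(z_0)}
\end{equation}
for every multivalued analytic $F$ on $\Omega$ such that $F/\Delta$ is single-valued and $|F|$ has a harmonic majorant. The integral is taken over both sides of $S$, against harmonic measure at $z_0$.
\end{defi}

The theorem of Sodin and Yuditskii reads as follows. Let $S$ be a Widom set with DCT and, if it is unbounded, with finite total gap length. Then the Dirichlet data identify $\cR(S)$ with a product of circles, the Abel map turns the shift into a translation of a torus, and every element of $\cR(S)$ is almost periodic with purely absolutely continuous spectrum. It was first stated for homogeneous sets \cite{SY95,SY97,GY}; see \cite{VY,DY} for the present generality.

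These results give sufficient conditions. Our purpose is to show that \textbf{the conditions of Sodin and Yuditskii are also necessary}. We say that $S$ has no null portions if every open interval that meets $S$ meets it in a set of positive Lebesgue measure.

\begin{thmi}
Let $S\subset\R$ be a regular compact set with no null portions. The following statements are equivalent.

$(1)$ Every $J\in\cR(S)$ is almost periodic.

$(2)$ There is a homeomorphism of $\cR(S)$, with the topology of pointwise convergence of the coefficients, onto a torus of finite or countable dimension that turns the shift into a translation.

$(3)$ $S$ is a Widom set and DCT holds.
\end{thmi}

One almost periodic element is not enough in Theorem~I, as Remark~\ref{rem:1}(c) shows. It is enough in the absence of resonances. The \emph{label} $N_j$ of a gap of an almost periodic operator is the value of the integrated density of states on $G_j$. We call a family of labels \emph{independent} if it is linearly independent over $\mathbb Q$; for Jacobi matrices the number $1$ is added to the family.

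\begin{thmii}
Let $H$ be an almost periodic reflectionless Schr\"odinger operator or Jacobi matrix with regular spectrum $S$. Assume that its gap labels are independent. Then $S$ is a Widom set with finite total gap length, DCT holds, and the hull of $H$ is all of $\cR(S)$. In particular, $H$ has purely absolutely continuous spectrum.
\end{thmii}

\begin{remark}\label{rem:1}
(a) The closest earlier result is due to Volberg and Yuditskii \cite{VY}, with a continuum version by Damanik and Yuditskii \cite{DY}. They assume that $S$ is a Widom set, that its frequencies are independent, and that all reflectionless measures on $S$ are absolutely continuous. They prove that if DCT fails, then no element of $\cR(S)$ is almost periodic. The third assumption is not automatic; see \cite{Li}. Theorem~I makes none of the three assumptions. To our knowledge, the Widom condition itself has not been derived from almost periodicity before, with or without independence. See also \cite{DLS} for a recent study of the almost periodicity properties that arise in this theory.
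\\[1mm]
(b) For Chebyshev polynomials, Christiansen, Simon, Yuditskii and Zinchenko \cite{CSYZ} showed that bounded Widom factors and independent frequencies imply the Widom condition. Almost periodicity does not bound the Widom factors in any direct way. It bounds the fluctuations of the eigenvalue count in each gap. We pass from the second bound to the first for operators with specially chosen Dirichlet data.
\\[1mm]
(c) Avila, Last, Shamis and Zhou \cite{ALSZ} found frequencies for which the spectrum of the subcritical almost Mathieu operator is not a Widom set. This spectrum is regular and has no null portions \cite{BJ,Av}. By Theorem~I, its isospectral class contains matrices that are not almost periodic. Thus on the lattice the picture of \cite{DGL} cannot extend to all frequencies, however small the coupling.
\\[1mm]
(d) Suppose that an almost periodic Jacobi matrix has $\inf a_n>0$ and zero Lyapunov exponent on its whole spectrum. Then the spectrum is regular by the Thouless formula, and the matrix is reflectionless by Kotani theory and \cite{R11}. By Theorem~II, it can have singular spectrum only if its labels are dependent, as they are for the critical almost Mathieu operator.
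\\[1mm]
(e) We prove Theorem~I only for Jacobi matrices. For Schr\"odinger operators with dependent labels we leave the converse open.
\end{remark}

Next we turn to spectra of measure zero. No reflectionless or regularity assumption is needed here.

\begin{thma}
Let $J$ be an almost periodic Jacobi matrix with spectrum $S$; the $a_n\ge0$ are allowed to vanish. Let $I$ be an open interval such that $S\cap I$ is nonempty, has no isolated points and has measure zero. Then the labels of the gaps contained in $I$ are not independent.
\end{thma}

Jacobi matrices associated with real quadratic Julia sets are limit periodic \cite{BBM}. On the basis of numerical evidence, Mantica \cite{Ma1,Ma2} conjectured that almost periodicity holds, at least asymptotically, for the self-similar and equilibrium measures of affine iterated function systems. Kr\"uger and Simon \cite{KS} state the conjecture for the classical Cantor measure. Here a one-sided sequence is asymptotically almost periodic if it differs from an almost periodic sequence by one that tends to zero.

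For $r=(r_1,r_2)$ in the triangle $r_1,r_2>0$, $r_1+r_2<1$, let $C_r\subset[0,1]$ be the attractor of the maps
\[
\phi_1^r(x)=r_1x,\qquad \phi_2^r(x)=1-r_2+r_2x.
\]

\begin{thmb}
For all $r$ outside a meager set of Lebesgue measure zero the following holds. Let $\mu$ be a measure with support $C_r$ that is regular in the sense of Stahl and Totik, for instance the equilibrium measure or any self-similar measure. Then the Jacobi parameters of $\mu$ are not asymptotically almost periodic.
\end{thmb}

Theorem~B does not decide the middle thirds set. There Theorem~A shows that the conjecture requires rational relations among the harmonic measures in every portion of the set.

The paper is organized as follows. Theorem~A is proved in Section~\ref{sec.2} and Theorem~B in Section~\ref{sec.3}. Section~\ref{sec.4} sets up the finite gap approximations. Sections~\ref{sec.5} and~\ref{sec.6} treat the Widom condition and DCT. Theorems~I and~II are proved in Section~\ref{sec.7}.

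\section{Proof of Theorem~A}\label{sec.2}

In this section $a_n\ge0$. Let $J_I$ denote the restriction of $J$ to $I\subset\Z$. Let $g$, $r_+$, $r_-$ be the diagonal resolvent elements of $J$ at the site $0$, of $J_{[1,\infty)}$ at $1$, and of $J_{(-\infty,-1]}$ at $-1$. Then
\begin{equation}\label{eq:schur}
-\frac1g=z-b_0+a_0^2r_++a_{-1}^2r_-,\qquad
-\frac1{r_+(z;J)}=z-b_1+a_1^2r_+(z;TJ).
\end{equation}
Let $\nu_+$ and $\nu_-$ be the measures of the Herglotz functions $a_0^2r_+$ and $a_{-1}^2r_-$, and let $\nu=\nu_++\nu_-$.

Suppose that $J$ has no spectrum in $G_j$. Then $g$ is increasing there, so there is $\mu_j\in[E_j^-,E_j^+]$ with $g<0$ to its left and $g>0$ to its right. If $\mu_j\in G_j$, the restriction of $\nu$ to $G_j$ is an atom at $\mu_j$. It belongs to exactly one of $\nu_\pm$, since otherwise the two half-line eigenfunctions would combine to an eigenfunction of $J$. Let $\ve_j=\pm$ be the corresponding sign. Identifying the two signs at the endpoints, we obtain a point $(\mu_j,\ve_j)$ of a circle $\cC_j$. It depends continuously on $J$, as long as $G_j$ stays free of spectrum. The collection $D(J)=(\mu_j,\ve_j)_j\in\cD:=\prod_j\cC_j$ is the \emph{divisor} of $J$.

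For $n\ge0$ let $\cN_j(n;J)$ be the number of eigenvalues of $J_{[1,n]}$ below the midpoint of $G_j$. For $n<0$ set $\cN_j(n;J)=-\cN_j(-n;T^nJ)$. By \eqref{eq:schur}, the product $\prod_{l=0}^{n-1}r_+(z;T^lJ)$ is the reciprocal of the determinant of $J_{[1,n]}-z$ with $a_n^2r_+(z;T^nJ)$ subtracted from the last diagonal entry. This modification changes the argument by at most $\pi$. Moreover, $J_{[1,n]}$ has at most two eigenvalues in $G_j$. Hence, for $E\in G_j$ and $n\ge1$,
\begin{equation}\label{eq:count}
\frac1\pi\sum_{l=0}^{n-1}\arg r_\pm(E+i0;T^lJ)=\cN_j(n;J)+O(1),
\end{equation}
with an absolute constant; the case of $r_-$ follows by reflection.

The next lemma is a form of the gap labelling argument of Johnson and Moser \cite{JM}. We include the proof because the $a_n$ may vanish.

\begin{lemma}\label{lem:phase}
Let $X$ be the hull of an almost periodic Jacobi matrix, and let $E\in G_j$. Then
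\begin{equation}\label{eq:bounded}
\cN_j(n;J)=nN_j+O(1),\qquad n\in\Z,\ J\in X.
\end{equation}
Moreover, there are continuous functions $F_\pm:X\to\R$ and $\chi_\pm:X\to\C$ with
\[
w_\pm:=\frac{r_\pm(E)-i}{r_\pm(E)+i}=\chi_\pm e^{2\pi iF_\pm},\qquad \chi_\pm\circ T=e^{\mp2\pi iN_j}\chi_\pm .
\]
If $r_+(E)=\infty$ then $a_0>0$, and if $r_-(E)=\infty$ then $a_{-1}>0$.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $r=r_+$. The entries $R_{mn}$ of $(J-z)^{-1}$ are continuous on $X\times(\C_+\cup G_j)$, and
\[
r=\frac{R_{11}}{1-a_0R_{01}},\qquad a_0r=-\frac{R_{01}}{R_{00}}.
\]
Where the first denominator vanishes, $a_0>0$ and $R_{01}\ne0$, so the second formula applies. Thus $r$ is a continuous map to the sphere, and $r=\infty$ implies $a_0>0$. With $r'=r(z;TJ)$, set
\[
f=r\,\frac{r'+i}{r+i}=\frac{r'+i}{1-i(z-b_1+a_1^2r')}.
\]
The second expression shows that $f$ is continuous and omits the closed negative imaginary axis; it equals $i/a_1^2$ where $r'=\infty$. So $\arg f\in(-\pi/2,3\pi/2)$ is continuous. By the first expression and \eqref{eq:count}, at $z=E$ we have
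\[
\theta_n:=\sum_{l=0}^{n-1}\arg f(T^lJ)=\pi\cN_j(n;J)+O(1),\qquad w_+(TJ)=e^{-2i\arg f(J)}w_+(J).
\]
The function equal to $w_+(T^nJ)e^{-2is\arg f(T^nJ)}$ at $n+s$, $0\le s\le1$, is unimodular and almost periodic on $\R$. By Bohr's theorem its argument is linear up to a bounded term. Hence $\theta_n=\pi nN_j+O(1)$. By the Gottschalk--Hedlund theorem, $\arg f=\pi(N_j+F_+-F_+\circ T)$ with $F_+$ continuous. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:onto}
Suppose that the labels $N_j$, $j\in\mathcal K$, are independent. Then every point of $\prod_{j\in\mathcal K}\cC_j$ is attained by the divisor of some element of $X$.
\end{lemma}

\begin{proof}
By compactness and continuity we may assume that $\mathcal K=\{1,\dots,m\}$ and that the prescribed $\mu_j$ lie in the open gaps. Apply Lemma~\ref{lem:phase} with $E=\mu_j$ and the sign $\ve_j$, and write $w_j=\chi_je^{2\pi iF_j}$. We need a point of $X$ where all $w_j$ equal $1$, because there $r_{\ve_j}$ has a pole at $\mu_j$.

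View $X$ as a compact abelian group. Each $\chi_j$ is a unimodular constant times a character $\gamma_j$. By independence, the $\gamma_j$ freely generate a subgroup of the dual group $\widehat X$. Since $\R^m$ is divisible, the assignment $\gamma_j\mapsto e_j$ extends to a homomorphism $\widehat X\to\R^m$. Its dual is a continuous map $\iota:\R^m\to X$ with $\gamma_j(\iota(t))=e^{2\pi it_j}$. The map $t\mapsto(t_j+F_j(\iota(t)))_j$ is a bounded continuous perturbation of the identity of $\R^m$. By Brouwer's theorem it is onto.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Suppose that the labels are independent. Choose disjoint closed intervals $I_\pm\subset I$ with endpoints in $S$, each containing infinitely many gaps. Let $K=S\cap I_+$. Let $q$ be the Stieltjes transform of a finite measure on $K$ that has atoms at the endpoints of all gaps in $I_+$. For real $c$, the function $q-c$ has one zero $\mu_j$ in each of these gaps. Since $|K|=0$, spectral averaging for rank one perturbations \cite{Si} allows us to choose $c$ so that the measure of $-1/(q-c)$ does not charge $K$.

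By Lemma~\ref{lem:onto}, some element of the hull has the data $(\mu_j,+)$ in the gaps in $I_+$, and has the midpoint with the sign $-$ in the gaps in $I_-$. For this element, $g$ and $q-c$ have the same boundary argument almost everywhere on $I_+$. By the exponential Herglotz representation, their quotient is analytic and positive on the interior of $I_+$. There $\nu$ is therefore carried by the points $\mu_j$, and these belong to $\nu_+$. So $\nu_-$ vanishes on the interior of $I_+$.

On the other hand, $\nu_-$ has infinitely many atoms in $I_-$, so $a_n>0$ for all $n\le-1$. Hence $\supp\nu_-$ is the spectrum of $J_{(-\infty,-1]}$, which contains $S$ by almost periodicity. This is a contradiction.
\end{proof}

\section{Proof of Theorem~B}\label{sec.3}

The gaps of $C_r$ are the intervals $G_v=\phi_v^r((r_1,1-r_2))$, where $v$ runs over the finite words in $\{1,2\}$ and $\phi^r_v$ is the corresponding composition. Let $\eta_v(r)$ be the equilibrium measure of the part of $C_r$ to the left of $G_v$.

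\begin{lemma}\label{lem:analytic}
Each $\eta_v$ is real-analytic in the triangle.
\end{lemma}

\begin{proof}
Fix $r^0$, and write $\phi_i^0$ and $\Omega_0$ for the corresponding maps and domain. Let $B$ be a closed disk centered at $1/2$, with radius so close to $1/2$ from above that the disks $B_i=\phi_i^0(B)$ are disjoint and lie in its interior. Take smooth functions $\beta_i$, equal to $1$ near $B_i$, with disjoint supports in the interior of $B$. Outside the interiors of the $B_i$ set
\[
f_r=\mathrm{id}+\sum_i\beta_i\,\big(\phi_i^r\circ(\phi_i^0)^{-1}-\mathrm{id}\big),
\]
and extend $f_r$ by the rule $f_r\circ\phi_i^0=\phi_i^r\circ f_r$ on $B$. For $r$ near $r^0$ this is a diffeomorphism of $\Omega_0$ onto the complement of $C_r$. It pulls the Dirichlet integral back to $\int A_r\nabla u\cdot\nabla u$. The matrix $A_r$ is the identity outside $B$, and inside $B$ it repeats its values on $B\setminus(B_1\cup B_2)$. Thus $A_r$ is uniformly elliptic and is analytic in $r$ with values in $L^\infty$.

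Let $\chi$ be a smooth function equal to $1$ near the part of $C_{r^0}$ to the left of $G_v$, and to $0$ near the rest. The harmonic measure of the corresponding part of $C_r$, composed with $f_r$, is the solution $u_r\in\chi+H_0^1(\Omega_0)$ of $\operatorname{div}A_r\nabla u_r=0$. By the Neumann series, $u_r$ is analytic in $r$. So is $\eta_v(r)=u_r(\infty)$, which is the mean of $u_r$ over a large circle.
\end{proof}

\begin{lemma}\label{lem:indep}
No nontrivial integer combination of the functions $\eta_v$ is constant.
\end{lemma}

\begin{proof}
Fix $0<p<1$, and let $r=(1-s)(p,1-p)$ with $s\downarrow0$. At $s=0$ the attractor is $[0,1]$, and $G_v$ shrinks to a point $x_v(p)$. Let $\pi_s:[0,1]\to C_r$ send a point to the point with the same address. Then $\pi_s\to\mathrm{id}$ uniformly. An interval $(x,y)$ contains a cylinder of length at least $c|x-y|$, so $|\pi_s(x)-\pi_s(y)|\ge c'|x-y|^2$ for small $s$. By dominated convergence, the logarithmic energy of the image of the arcsine law under $\pi_s$ tends to the energy of the arcsine law. The equilibrium measure of $C_r$ has no larger energy. By lower semicontinuity and uniqueness, it tends weakly to the arcsine law. Thus
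\[
\pi\eta_v(r)\to\theta_v(p):=\arccos(1-2x_v(p)).
\]
If $\sum n_v\eta_v$ is constant, then so is $\sum n_v\theta_v$, and therefore
\[
\sum_vn_v\,\frac{x_v'}{\sqrt{x_v(1-x_v)}}=0 .
\]
We have $x_\emptyset=p$, $x_{1v}=px_v$ and $x_{2v}=p+(1-p)x_v$. So the $x_v$ are distinct polynomials of degree $d_v=|v|+1$, with leading coefficient $\pm1$ and $x_v(0)=0$. Square roots of rational functions that are pairwise inequivalent modulo squares are linearly independent over $\C(p)$. It remains to show that the polynomials $x_v(1-x_v)$ are pairwise inequivalent.

The function $u_v=e^{i\theta_v}$ is rational on the curve $y^2=x_v(1-x_v)$ and satisfies $u_v+u_v^{-1}=2-4x_v$. It is not constant and has no zeros or poles over finite $p$. In particular, $x_v(1-x_v)$ is not a square. The function $u_v$ has a pole of order $d_v$ at one of the two points over $p=\infty$, where $|u_v|\sim4|p|^{d_v}$, and a zero of the same order at the other. Suppose that two words $v,\tilde v$ define the same curve. For one choice of sign, $u_v^{d_{\tilde v}}u_{\tilde v}^{\pm d_v}$ has no zeros or poles and is constant. The constant is $1$, as one sees at $p=0$. At infinity this gives $4^{d_{\tilde v}}=4^{d_v}$. Then $u_vu_{\tilde v}^{\pm1}$ is constant and equal to $1$, so $x_v=x_{\tilde v}$ and $v=\tilde v$.
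\end{proof}

\begin{proof}[Proof of Theorem~B]
By the two lemmas, the numbers $1$ and $\eta_v(r)$ are independent for all $r$ outside a countable union of zero sets of nontrivial analytic functions. Fix such an $r$. Suppose that the Jacobi parameters of $\mu$ are asymptotic to those of an almost periodic matrix $J$. The spectrum of $J$ is the essential spectrum of $J_{[1,\infty)}$, which is $C_r$. Its density of states is the limiting zero distribution of the orthogonal polynomials of $\mu$. For regular $\mu$ this is the equilibrium measure \cite{ST}. So the labels are the $\eta_v(r)$, in contradiction with Theorem~A.

Finally, a self-similar measure gives mass at least $c\delta^{A}$ to every interval of radius $\delta\le1$ centered in $C_r$. It is therefore regular by \cite[Theorem~4.2.3]{ST}.
\end{proof}

\section{Finite Gap Approximations}\label{sec.4}

In Sections~\ref{sec.4}--\ref{sec.6}, $S$ is a regular compact set with infinitely many gaps. Let $S_m$ be its convex hull with $G_1,\dots,G_m$ removed. A superscript $m$ marks objects defined for $S_m$.

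Let $\omega(z,B)$ be harmonic measure in $\Omega$. Let $\omega_k(z)$ be the harmonic measure of the part of $S$ to the left of $G_k$, and let $\eta_k=\omega_k(\infty)$. Set $u_k=\omega_k$ to the right of $G_k$ and $u_k=\omega_k-1$ to its left. As $m\to\infty$, we have $\cG^m\uparrow\cG$, $\omega_k^m\to\omega_k$, $c_j^m\to c_j$ and $\capa S_m\to\capa S$.

Remove finitely many gaps from the convex hull of $S$. Let $I$ be one of the resulting intervals, and $B$ a nonempty union of the others. Then, with $C$ independent of large $m$,
\begin{equation}\label{eq:harnack}
C^{-1}\cG^m\le\omega^m(\cdot,S_m\cap B)\le C\cG^m\quad\text{on }I.
\end{equation}
Indeed, this holds on a fixed Jordan curve that surrounds $I$ and no other interval, and the maximum principle applies inside it. In particular $|u_k^m|\le C_k\cG$ on the gaps other than $G_k$, and $u_k^m\to u_k$ uniformly on each of them.

For a divisor $D$ define
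\begin{gather*}
\Xi(D)=\sum_j\ve_j\cG(\mu_j),\qquad \Lambda_k(D)=\sum_{j\ne k}\ve_ju_k(\mu_j),\\
\cA_k(D)=\frac12\sum_j\big[\omega_k(c_j)+\ve_j\omega_k(\mu_j)\big]\mod1 .
\end{gather*}
For now these are used only for the sets $S_m$, where the sums are finite. We write $\Xi(J)$ for $\Xi(D(J))$, and so on.

Consider multivalued analytic functions on $\Omega$ with single-valued modulus. Such a function has a character $\alpha=(\alpha_k)_k\in\T^\infty=(\R/\Z)^{\mathbb N}$. It is normalized so that the function $B_z$ with $|B_z|=e^{-\cG(\cdot,z)}$ has the character $\omega(z):=(\omega_k(z))_k$. Let $H^p(\alpha)$ be the space of those $f$ with character $\alpha$ for which $|f|^p$ has a harmonic majorant. The value of the least majorant at $\infty$ is $\|f\|_p^p$. Set
\[
K_z(\alpha)=\sup\{|f(z)|^2:f\in H^2(\alpha),\ \|f\|_2\le1\},\qquad K(\alpha)=K_\infty(\alpha).
\]

We use the following known facts. For (F1)--(F3) see \cite{Wi,SY97,Te}; for (F4) see \cite{R11,PR}.

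(F1) The divisor map is a homeomorphism of $\cR(S_m)$ onto $\prod_{j\le m}\cC_j$. One has $g=\prod_j(z-\mu_j)/\sqrt{Q(z)}$, where $Q$ is the monic polynomial with simple zeros at the band edges. On $S_m$, the measure $\nu$ is absolutely continuous and $\nu_+=\nu_-$.

(F2) The Abel map $\cA^m$ is a homeomorphism onto $\T^m$, and $\cA^m(TJ)=\cA^m(J)-\eta^m$.

(F3) $\log K^m(\cA^m(D))=-\sum_{j\le m}h_j^m-\Xi^m(D)$.

(F4) Any sequence $J^m\in\cR(S_m)$ has a pointwise convergent subsequence. The limit is reflectionless on $S$ and has its spectrum in $S$. If $S$ has no null portions, it belongs to $\cR(S)$, and $\cR(S)$ is compact.

We also need Szeg\H{o}'s formula and a version of (F2) with values in $\R$ rather than $\R/\Z$.

\begin{lemma}\label{lem:ident}
For $J\in\cR(S_m)$, $k\le m$ and $n\in\Z$,
\begin{align}
\Xi^m(J)-\Xi^m(TJ)&=2\log(a_0/\capa S_m),\label{eq:szego}\\
\Lambda_k^m(T^nJ)-\Lambda_k^m(J)&=2\cN_k(n;J)-2n\eta_k^m+O(1),\label{eq:abel}
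\end{align}
with an absolute constant in $O(1)$.
\end{lemma}

\begin{proof}
Let $\psi_\pm$ be the Weyl solutions and
\[
\rho(z)=a_0^2\,r_+(z;J)\,r_-(z;TJ)=\frac{\psi_+(1)\,\psi_-(0)}{\psi_+(0)\,\psi_-(1)} .
\]
Since $J$ is reflectionless, $|\rho|=1$ on $S_m$. The poles of $\rho$ in the gaps come from the data $(\mu_j,+)$ of $J$ and $(\mu_j,-)$ of $TJ$. The remaining data give its zeros. Also $\rho\sim a_0^2z^{-2}$ at infinity. With primes for the data of $TJ$, we get
\[
\log|\rho(z)|=-2\cG^m(z)+\sum_j\ve_j\cG^m(z,\mu_j)-\sum_j\ve_j'\cG^m(z,\mu_j').
\]
Letting $z\to\infty$ gives \eqref{eq:szego}.

For $t$ in a gap, $-\cG^m(z,t)=\log|z-t|-\int\log|z-s|\,\omega^m(t,ds)+\mathrm{const}$. Its harmonic conjugate in $\C_+$, normalized to vanish on the real axis near $-\infty$, equals $\pi(\omega_k^m(t)-1_{t<E})$ at $E\in G_k$, $E\neq t$. For $t=\infty$ it equals $\pi\eta_k^m$. Pass to conjugates in the formula for $\log|\rho|$ and sum along the orbit. The terms with $j=k$ telescope to $O(1)$, and \eqref{eq:count} gives \eqref{eq:abel}.
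\end{proof}

If $J^m\to J$, then $|\cN_k(n;J^m)-\cN_k(n;J)|\le2$ for each fixed $n$ and all large $m$. So the right-hand sides of \eqref{eq:szego} and \eqref{eq:abel} pass to the limit, the latter up to $O(1)$, even when the series on the left diverge.

\section{The Widom Condition}\label{sec.5}

\begin{prop}\label{prop:widom}
If $S$ has no null portions and every $J\in\cR(S)$ is almost periodic, then $\sum_jh_j<\infty$.
\end{prop}

The plan is to exhibit two operators whose half-line spectral measures differ by atoms at the critical points, and which both have bounded Widom factors. Each atom contributes $2h_j$ to the growth rate of a Hankel determinant, so the sum of these contributions must be finite.

Let $I_1,I_2,I_3$ be the three intervals that form $S_2$. Constants below do not depend on $m$ or $n$. We first sharpen \eqref{eq:harnack}.

\begin{lemma}\label{lem:ratio}
Let $B$ be a nonempty union of intervals $I_l$ with $l\ne i$, and let $\kappa=\omega^m(\cdot,S_m\cap B)/\cG^m$ on $I_i\setminus S_m$. Then
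\[
\sum_{j\le m,\ G_j\subset I_i}\ \osc_{G_j}\kappa\le C .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:harnack}, $\kappa$ is bounded. It suffices to show that $\kappa(t_2)\le\max(\kappa(t_1),\kappa(t_3))$ whenever $t_1<t_2<t_3$, because then the total variation of $\kappa$ is at most $2\sup\kappa$.

If this fails, there is $\lambda>0$ such that $\phi=\lambda\cG^m-\omega^m(\cdot,S_m\cap B)$ is positive at $t_1,t_3$ and negative at $t_2$. On $S_m$, the function $\phi$ equals $-1$ in $B$ and $0$ elsewhere. By the maximum principle, every component of $\{\phi>0\}$ contains $\infty$, and every component of $\{\phi<0\}$ meets $S_m\cap B$. So there is a path from $t_1$ to $t_3$ on which $\phi>0$, and a path from $t_2$ to a point of $B$ on which $\phi<0$. Since $\phi(\bar z)=\phi(z)$, both paths can be folded into the closed upper hemisphere. Their endpoints interlace on its boundary, so they meet. This is impossible.
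\end{proof}

Let $P$ be a nonempty proper subset of $\{1,2,3\}$ and $I_P=\bigcup_{i\in P}I_i$. Set $s_j=+$ if $G_j\subset I_P$, and $s_j=-$ otherwise. Let $J^{P,m}\in\cR(S_m)$ have the divisor $D^{P,m}=(c_j^m,s_j)_{j\le m}$. Pass to a subsequence along which $J^{P,m}\to J^P\in\cR(S)$ for all $P$.

\begin{lemma}\label{lem:frozen}
If $J^P$ is almost periodic, then its coefficients satisfy
\[
\sup_{n\ge1}\Big|\log\frac{a_0a_1\cdots a_{n-1}}{(\capa S)^n}\Big|<\infty .
\]
\end{lemma}

\begin{proof}
Let $u=1_{I_P}-\omega^m(\cdot,S_m\cap I_P)$ and $\Lambda(D)=\sum_{3\le j\le m}\ve_ju(\mu_j)$. On the gaps with $j\ge3$, the function $u$ is a combination of $u_1^m$ and $u_2^m$. So
\begin{equation}\label{eq:comb}
\Lambda=\sigma_1\Lambda_1^m+\sigma_2\Lambda_2^m+O(1),
\end{equation}
where $\sigma_1,\sigma_2\in\{0,\pm1\}$ depend only on $P$. On each of these gaps $u=s_j\kappa\,\cG^m$, with $\kappa$ as in Lemma~\ref{lem:ratio}.

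Let $D$ be any divisor of $S_m$, and put $t_j=h_j^m-s_j\ve_j\cG^m(\mu_j)\ge0$. Then
\[
s_ju(c_j^m)-\ve_ju(\mu_j)\ge\kappa(c_j^m)\,t_j-h_j^m\osc_{G_j}\kappa .
\]
The $h_j^m$ are uniformly bounded, and $|\Xi^m(D^{P,m})-\Xi^m(D)|\le\sum_jt_j$. Summing over $j$ and using \eqref{eq:harnack} and Lemma~\ref{lem:ratio}, we obtain
\begin{equation}\label{eq:key}
c\,|\Xi^m(D^{P,m})-\Xi^m(D)|\le\Lambda(D^{P,m})-\Lambda(D)+C .
\end{equation}

Take $D=D(T^nJ^{P,m})$. Insert \eqref{eq:szego}, \eqref{eq:abel} and \eqref{eq:comb}, and let $m\to\infty$ with $n$ fixed. The right-hand side of \eqref{eq:key} becomes
\[
Y_n=-2\sum_{k=1,2}\sigma_k\big(\cN_k(n;J^P)-n\eta_k\big)
\]
up to a bounded term. We conclude that $Y_n\ge-C$ for all $n\in\Z$, and that
\[
2c\,\Big|\log\frac{a_0\cdots a_{n-1}}{(\capa S)^n}\Big|\le Y_n+C,\qquad n\ge1 .
\]
By \eqref{eq:bounded}, $Y_n$ is a linear function of $n$ plus a bounded one. Since it is bounded below on $\Z$, it is bounded.
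\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:widom}]
Fix $i\in\{1,2,3\}$, choose $l\ne i$, and let $P=\{l\}$, $P'=\{i,l\}$. Denote by $d_n(\sigma)$ the Gram determinant of $1,t,\dots,t^{n-1}$ in $L^2(\sigma)$. For the measure $\nu_+$ of a Jacobi matrix, $d_n(\nu_+)=\prod_{k=0}^{n-1}(a_0\cdots a_k)^2$. So Lemma~\ref{lem:frozen} gives
\begin{equation}\label{eq:upper}
\log d_n(\nu_+^{P'})-\log d_n(\nu_+^P)\le Cn .
\end{equation}

By (F1), the matrices $J^{P,m}$ and $J^{P',m}$ have the same function $g^m$. Their measures $\nu_+$ differ by the atoms of $\nu$ at the points $c_j^m\in I_i$, which have the masses $1/(g^m)'(c_j^m)$. Hence, for every finite set $\cF$ of indices with $G_j\subset I_i$,
\[
\nu_+^{P'}\ge\nu_+^P+\sum_{j\in\cF}p_j\delta_{c_j},\qquad p_j=1/g'(c_j)>0 .
\]
The support of $\nu_+^P$ lies in the union of $S$ and the points $c_j\in I_l$.

Let $\sigma$ be a finite measure whose support $Z$ lies in $S\cup\{c_j\}_{j}$ and contains $S$, and let $c\in\R\setminus Z$. Then
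\[
\frac{d_n(\sigma+p\delta_c)}{d_n(\sigma)}=1+p\max_{\deg q<n}\frac{|q(c)|^2}{\int|q|^2d\sigma}\ge\frac p{\sigma(\R)}\max_{\deg q<n}\frac{|q(c)|^2}{\max_Z|q|^2}.
\]
Since $Z\setminus S$ is countable, $Z$ and $S$ have the same Green function. Testing with Fekete polynomials \cite[\S5.5]{Ra} shows that the last expression is at least $\exp(2n\cG(c)-o(n))$. Add the atoms one at a time, and use that $d_n$ is monotone in the measure. This gives
\[
\log d_n(\nu_+^{P'})-\log d_n(\nu_+^P)\ge2n\sum_{j\in\cF}h_j-o(n).
\]
By \eqref{eq:upper}, $\sum_{j\in\cF}h_j\le C/2$ for all $\cF$. As $i$ is arbitrary, the proposition follows.
\end{proof}

\section{The Direct Cauchy Theorem}\label{sec.6}

In this section $S$ is a Widom set. By \eqref{eq:harnack}, the series for $\Xi$, $\Lambda_k$ and $\cA_k$ (the last one modulo $1$) converge uniformly. They define continuous functions on $\cD$. By dominated convergence,
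\begin{equation}\label{eq:dom}
\Xi^m(D^m)\to\Xi(D),\qquad\cA_k^m(D^m)\to\cA_k(D)\qquad\text{if }D^m\to D.
\end{equation}
In particular, $\cA:\cD\to\T^\infty$ is onto by (F2). Set
\[
W(\alpha)=\max_{\cA(D)=\alpha}\Xi(D)-\min_{\cA(D)=\alpha}\Xi(D).
\]
This function is bounded, nonnegative and upper semicontinuous. Let $\beta$ be the character of $\Delta$. The next lemma is essentially contained in \cite{VY}; we give a short proof.

\begin{lemma}\label{lem:width}
$(1)$ $\log K(\alpha)=-h-\min_{\cA(D)=\alpha}\Xi(D)$, and
\[
W(\alpha)=\log K(\alpha)+\log K(\beta-\alpha)+2h .
\]

$(2)$ $\int\log K\,d\alpha\le-h$. Consequently $\int W\,d\alpha=0$.

$(3)$ If $W\equiv0$, then DCT holds.
\end{lemma}

\begin{proof}
$(1)$ Restriction to the complement of $S_m$ gives $K(\alpha)\le K^m(\alpha_1,\dots,\alpha_m)$. Choose $D^m$ with $\cA^m(D^m)=(\alpha_1,\dots,\alpha_m)$, and pass to a limit point $D$. By (F3) and \eqref{eq:dom}, $\cA(D)=\alpha$ and $\log K(\alpha)\le-h-\Xi(D)$.

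Conversely, let $\cA(D)=\alpha$, and let $D^m$ be the truncation of $D$. The extremal functions for $K^m(\cA^m(D^m))$ form a normal family by Harnack's inequality. A limit point lies in the unit ball of $H^2(\alpha)$, and it shows that $\log K(\alpha)\ge-h-\Xi(D)$.

Reversing all signs in $D$ replaces $\Xi$ by $-\Xi$ and $\cA$ by $\beta-\cA$. This gives the formula for $W$.

$(2)$ By the same symmetry, $\Xi^m$ has mean zero over $\T^m$. Hence
\[
\int\log K\,d\alpha\le\int\log K^m\,d\alpha=-\sum_{j\le m}h_j^m\to-h .
\]

$(3)$ By inner--outer factorization on the universal cover, each $F\in H^1(\beta)$ can be written as $f_1f_2$, with $f_1\in H^2(\alpha)$, $f_2\in H^2(\beta-\alpha)$ for some $\alpha$, and $\|f_i\|_2^2=\|F\|_1$. Since $W(\alpha)=0$ and $|\Delta(\infty)|=e^{-h}$, we get $|F(\infty)|\le|\Delta(\infty)|\,\|F\|_1$. Apply this to $\Delta+tF$. As $|\Delta|=1$ almost everywhere on the boundary,
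\[
\Big|1+t\frac{F(\infty)}{\Delta(\infty)}\Big|\le\oint\Big|1+t\frac F\Delta\Big|\,d\omega,\qquad t\in\C .
\]
Equality holds at $t=0$, and differentiation there gives \eqref{eq:DCT}.
\end{proof}

Part (2) says nothing about a single orbit of the shift when the frequencies $\eta_k$ are dependent. The following lemma removes this difficulty. Let $\cH$ be the closure of $\Z\eta$ in $\T^\infty$, with Haar measure $d\gamma$.

\begin{lemma}\label{lem:coset}
For every $\alpha\in\T^\infty$ we have $\int_\cH W(\alpha+\gamma)\,d\gamma=0$.
\end{lemma}

\begin{proof}
The functions in $H^2(\alpha)$ that vanish at $z$ form the subspace $B_zH^2(\alpha-\omega(z))$, and multiplication by $B_z$ is isometric. Compute the Gram determinant of the reproducing kernels of $H^2(\alpha)$ at $\infty$ and at $z$ by orthogonalizing in both orders. Since $\omega(\infty)=\eta$ and $|B_\infty(z)|=|B_z(\infty)|$, the result is
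\begin{equation}\label{eq:gram}
K(\alpha)\,K_z(\alpha-\eta)=K_z(\alpha)\,K(\alpha-\omega(z)).
\end{equation}
We have $K\ge e^{-2h}$, and the unit balls of the spaces $H^2(\alpha)$ are uniformly bounded near $\infty$. So for $z$ in a fixed neighborhood of $\infty$, the function $\log K_z$ is bounded on $\T^\infty$. It is upper semicontinuous by normal families.

Put $M(\alpha)=\int_\cH\log K(\alpha+\gamma)\,d\gamma$. Take logarithms in \eqref{eq:gram} and integrate over a coset of $\cH$. The terms with $K_z$ cancel, and
\[
M(\alpha)=M(\alpha-\omega(z)).
\]
These points $\omega(z)$ generate a dense subgroup of $\T^\infty$. Indeed, if a finite sum $\sum n_k\omega_k(z)$ is an integer for all $z$ near $\infty$, then it is constant in $\Omega$, and its boundary values show that all $n_k$ vanish.

The function $M$ is upper semicontinuous. Each set $\{M\ge c\}$ is therefore closed and invariant under a dense subgroup, so it is empty or everything. Thus $M$ is constant, and $M=\int\log K\,d\alpha\le-h$. Finally,
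\[
0\le\int_\cH W(\alpha+\gamma)\,d\gamma=M(\alpha)+M(\beta-\alpha)+2h\le0 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:dct}
Suppose that every divisor is the divisor of an almost periodic $J\in\cR(S)$ for which $\cA(T^nJ)=\cA(J)-n\eta$, $n\in\Z$. Then DCT holds.
\end{prop}

\begin{proof}
Given $\alpha$, choose such matrices $J_1,J_2$ whose divisors realize the maximum and the minimum in $W(\alpha)$. The sequence
\[
f(n)=|\Xi(T^nJ_1)-\Xi(T^nJ_2)|
\]
is almost periodic, and $0\le f(n)\le W(\alpha-n\eta)$. Translation by $\eta$ is uniquely ergodic on $\alpha+\cH$, and $W$ is upper semicontinuous. So the mean value of $f$ is at most $\int_\cH W(\alpha+\gamma)\,d\gamma=0$. A nonnegative almost periodic sequence with mean zero vanishes. Hence $W(\alpha)=f(0)=0$, and Lemma~\ref{lem:width}(3) applies.
\end{proof}

\section{Proof of Theorems~I and~II}\label{sec.7}

Both theorems are classical for finitely many gaps, so we assume that there are infinitely many.

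\begin{proof}[Proof of Theorem~I]
The implication $(3)\Rightarrow(2)$ is the theorem of Sodin and Yuditskii. Statement $(2)$ implies $(1)$, because $a_0$ and $b_0$ are continuous functions on the torus.

Assume $(1)$. By Proposition~\ref{prop:widom}, $S$ is a Widom set. Given a divisor $D$, let $J^m\in\cR(S_m)$ have the truncated divisor. By (F4), a subsequence converges to some $J\in\cR(S)$, and $D(J)=D$. By (F2) and \eqref{eq:dom}, $\cA(T^nJ)=\cA(J)-n\eta$. This $J$ is almost periodic by assumption, so Proposition~\ref{prop:dct} gives DCT.
\end{proof}

\begin{proof}[Proof of Theorem~II]
Let $X$ be the hull of $H$. In the Jacobi case, $S$ has no null portions by Theorem~A, so $X\subset\cR(S)$ by (F4).

\emph{Step 1: Schr\"odinger operators.} We describe how the tools above carry over. The Weyl functions $m_\pm$ replace $r_\pm$, so that $-1/g=m_++m_-$. The Dirichlet problem on $[0,x]$ replaces $J_{[1,n]}$. The argument of $w_\pm(T^xH)$ is twice a Pr\"ufer angle, so Lemma~\ref{lem:phase} holds by Bohr's theorem, as in \cite{JM}. Lemma~\ref{lem:onto} follows with the same proof. All elements of $X$ are reflectionless \cite{R07}.

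Choose an element of $X$ with $\mu_j=E_j^+$ for all $j$. The trace formula of \cite{GS} gives $V(0)=\min S-\sum_j|G_j|$ for it, so the total gap length is finite. The potentials in $\cR(S_m)$ are then uniformly bounded. Facts (F1) and (F2) hold with $\cA^m(T^xH)=\cA^m(H)-x\eta^m$, where $\eta_k^m$ now denotes the gap labels for $S_m$. The first two assertions of (F4) hold with weak-$*$ convergence of the potentials \cite{Cr,R07}. Formula \eqref{eq:abel} is (F2) lifted to $\R$, because $\frac12\ve_k\omega_k^m(\mu_k)$ is an angle on $\cC_k$ that makes $\cN_k(x)+O(1)$ turns. Finally, \eqref{eq:harnack}, \eqref{eq:dom} and Lemma~\ref{lem:width} concern only the domain $\Omega$, and they are transferred by the map $z\mapsto1/(z_0-z)$.

From now on the two cases are treated together.

\emph{Step 2: an extremal element of the hull.} We have $\partial_z\omega_1^m=q(z)/\sqrt{Q(z)}$, where $q$ has degree $m-1$. It has one zero $\mu_j^m$ in each gap $G_j$, $2\le j\le m$, namely the point where $|u_1^m|$ attains its maximum $p_j^m$. Let $H^m\in\cR(S_m)$ have the data $(\mu_j^m,-\operatorname{sgn}u_1^m)$ in these gaps, and the midpoint $\mu_1$ with the sign $+$ in $G_1$. Pass to a subsequence along which $H^m\to H^*$ and all the bounded sequences $\eta_k^m$ converge, to limits $\eta_k$. By (F1), the function $g$ of $H^*$ is
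\[
g(z)=c\,(z-\mu_1)\,\partial_z\omega_1(z),\qquad c\ne0 .
\]

We claim that $\nu$ is absolutely continuous on $S$. Its singular part is carried by the points $E$ where $g(E+iy)\to0$ as $y\downarrow0$. At such a point $E\in S$, regularity would give $|\omega_1(E+iy)-\omega_1(E)|=o(y)$. But $|\omega_1-\omega_1(E)|$ is a positive harmonic function in $\C_+$, and so it is at least $c'y$ at $E+iy$. This proves the claim.

By Lemma~\ref{lem:onto}, some element of $X$ has the divisor $D(H^*)$. For an operator that is reflectionless on $S$ with spectrum in $S$, the divisor determines $g$, and hence $\nu$. It also distributes the atoms in the gaps between $\nu_+$ and $\nu_-$, while the absolutely continuous part is shared equally. By the claim, both half-line measures are determined. Hence $H^*\in X$.

\emph{Step 3: the Widom condition.} By the choice of the divisor of $H^m$,
\[
\Lambda_1^m(T^xH^m)-\Lambda_1^m(H^m)=\sum_{2\le j\le m}\big[p_j^m+\ve_ju_1^m(\mu_j)\big](T^xH^m),
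\]
and every term is nonnegative. Keep the terms with $j\le l$, use \eqref{eq:abel}, and let $m\to\infty$. With $p_j=\max_{G_j}|u_1|$, Lemma~\ref{lem:phase} gives
\[
0\le\sum_{2\le j\le l}\big[p_j+\ve_ju_1(\mu_j)\big](T^xH^*)\le2x(N_1-\eta_1)+C
\]
for all $x$ and $l$. Since $x$ takes both signs, $N_1=\eta_1$. The orbit of $H^*$ is dense in $X$, so the sum is at most $C$ on all of $X$. By Lemma~\ref{lem:onto}, $X$ contains an element with $\ve_ju_1(\mu_j)=p_j$ for all $j\ge2$. Hence $2\sum_{j\geq 2}p_j\le C$. By \eqref{eq:harnack}, $\sum_jh_j<\infty$.

\emph{Step 4: DCT.} The functions $\Lambda_k^m$ are now bounded uniformly in $m$. So \eqref{eq:abel} and \eqref{eq:bounded} give $\eta_k=N_k$ for every $k$. By (F2) and \eqref{eq:dom}, the identity $\cA(T^x\,\cdot\,)=\cA(\cdot)-x\eta$ holds on the orbit of $H^*$, and by continuity on $X$. Since the labels are independent, this translation is uniquely ergodic on the whole torus $\T^\infty$, where $\int W\,d\alpha=0$ by Lemma~\ref{lem:width}(2). Every divisor occurs in $X$ by Lemma~\ref{lem:onto}. The proof of Proposition~\ref{prop:dct} therefore applies with $\cH=\T^\infty$, and DCT holds.

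The theorem of Sodin and Yuditskii now shows that the divisor map is injective on $\cR(S)$ and that the spectrum is purely absolutely continuous. Since $X$ realizes all divisors, $X=\cR(S)$.
\end{proof}

\end{document}
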